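\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
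\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Fully nonlinear equations on the Wasserstein space]
{Fully nonlinear Hamilton--Jacobi equations on the Wasserstein space: Crandall--Lions solutions and particle limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a comparison principle for semicontinuous Crandall--Lions viscosity solutions of second-order Hamilton--Jacobi equations on the space of probability measures. The equations may be nonlinear and non-convex in all derivatives with respect to the measure. They include the Isaacs equations of games in which two players control the drift, the idiosyncratic volatility, and the common volatility of every particle. Apart from structure conditions as in finite dimensions, we assume only that the idiosyncratic noise is non-degenerate, and we show that this assumption cannot be dropped. The main tool is a smooth substitute for the squared Wasserstein distance. It is obtained by measuring this distance along the heat trajectories of two measures and averaging over a lacunary set of times. As an application, the values of the $N$-particle games on the torus converge as $N\to\infty$, also when the noise degenerates.
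\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}
Let $\cP$ be the set of Borel probability measures on the torus $\T=\R^d/\Z^d$, with the quadratic Wasserstein distance $W_2$. This paper is about equations of the form
\begin{equation}\label{E:intro}
\partial_t u+\int_\T H\bigl(x,\mu,\partial_\mu u(x),\partial_x\partial_\mu u(x)\bigr)\,\mu(dx)+\cI u=0,
\qquad (t,\mu)\in(0,T)\times\cP.
\end{equation}
The derivatives are those of Lions. The function $H$ is elliptic in its last argument and need not be convex or concave. The term $\cI u$, defined in Section~\ref{S:eq}, is an Isaacs operator that also involves the second derivative $\partial_\mu^2u$.

A typical source of \eqref{E:intro} is the following zero-sum game. There are $N$ particles with empirical measure $\mu^N_s$, and they move according to
\begin{equation}\label{E:SDE}
dX^i_s=\beta\,ds+\sigma\,dB^i_s+\sigma^0\,dB^0_s,\qquad i=1,\dots,N.
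\end{equation}
Here $B^0,\dots,B^N$ are independent Brownian motions, and the coefficients are evaluated at $(X^i_s,\mu^N_s,a^i_s,b^i_s)$. One player chooses $(a^i)_i$ to minimize, and the other chooses $(b^i)_i$ to maximize,
\begin{equation}\label{E:payoff}
\E\Bigl[\int_t^T\frac1N\sum_i\ell(X^i_s,\mu^N_s,a^i_s,b^i_s)\,ds+h(\mu^N_T)\Bigr].
\end{equation}

Our goal is to show that \eqref{E:intro} is well posed in the sense of Crandall and Lions, that is, with smooth test functions only. Such solutions arise directly as limits of approximating problems. Their comparison principle therefore also settles the convergence problem for \eqref{E:SDE}--\eqref{E:payoff}.

\subsection{Related research}
Without idiosyncratic noise, \eqref{E:intro} can be lifted to a Hilbert space of random variables. See Gangbo and Tudorascu \cite{GT}, Gangbo, Mayorga, and \'Swi\k{e}ch \cite{GMS}, and, for recent first-order results, Bertucci and Lions \cite{BL26}.

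Equations that are linear in $\partial_x\partial_\mu u$ were treated with an entropy penalization by Feng and Katsoulakis \cite{FK} and by Daudin and Seeger \cite{DS}. For such semilinear equations on the torus, Daudin, Jackson, and Seeger \cite{DJS} proved comparison and convergence of the particle approximations, allowing non-convex Hamiltonians and common noise.

Controlled volatility appears in Burzoni, Ignazio, Reppen, and Soner \cite{BIRS}, in Soner and Yan \cite{SY}, and in Bayraktar, Ekren, and Zhang \cite{BEZ}; see also Ekren, He, Lan, and Tan \cite{EHLT}. These works double variables with moment-based or Fourier-based distances. The controls then have to be independent of the position of the particle, or uniformly regular in it, which excludes a general nonlinearity under the integral in \eqref{E:intro}.

When each particle has its own controlled volatility, the available uniqueness results for smooth test functions concern Bellman equations. Cosso, Gozzi, Kharroubi, Pham, and Rosestolato \cite{CGKPR} and Bayraktar, Cheung, Ekren, Qiu, Tai, and Zhang \cite{BCEQTZ} compare continuous semisolutions with the value function of the control problem. They work on $\R^d$ and allow degenerate noise. Other notions of solution are due to Wu and Zhang \cite{WZ} and to Zhou, Touzi, and Zhang \cite{ZTZ}. Isaacs equations with controlled volatility were derived by Cosso and Pham \cite{CP}. Particle limits for one-player problems were obtained by Lacker \cite{La} and by Djete, Possama\"\i, and Tan \cite{DPT}. Talbi \cite{Tal} obtains such limits for general equations under the assumption that comparison holds.

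To the best of our knowledge, comparison for Crandall--Lions solutions and convergence of the particle approximations have remained open for equations that are non-convex in $\partial_x\partial_\mu u$. This is so even for $\partial_tu+\int F_0(\partial_x\partial_\mu u)\,d\mu=0$ with a uniformly elliptic $F_0$.

\subsection{The approach and the main difficulties}
In finite dimensions one penalizes by $\frac\alpha2|x-y|^2$, and the Crandall--Ishii lemma supplies two Hessians that satisfy a matrix inequality. For \eqref{E:intro}, this inequality is needed at almost every point of a coupling of two measures at once. If both measures have smooth positive densities, the Kantorovich potentials provide it. At a maximum point, however, the measures may be singular, and $W_2^2$ is not a test function there. An entropy penalization does not help, because $\nabla^2\log\mu$ cannot be integrated by parts inside a nonlinear $H$.

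Our approach resembles an idea of Bayraktar and Keller \cite{BK} (see also \cite{BGK}, and Tataru \cite{Ta} for an earlier use of the flow in a penalty). In their Hilbert space setting, the unbounded term is undefined at a given state. They replace it by a time average along trajectories of the coercive operator, where it is meaningful. They also double only the space variable, so that two trajectories are always compared at the same time and monotonicity applies. In our problem the coercive operator is the Laplacian, which is monotone for $W_2$. We build a time average into the penalty itself and use
\begin{equation}\label{E:penalty_intro}
\Psi(\mu,\nu)=\frac1J\sum_{j=1}^J\frac12W_2^2\bigl(e^{t_j\Delta}\mu,e^{t_j\Delta}\nu\bigr),
\qquad 1\gg t_1\gg\dots\gg t_J>0.
\end{equation}
For this reason we do not need the minimax solutions of \cite{BK}.

Each term of \eqref{E:penalty_intro} is a Gaussian-smoothed Wasserstein distance. Such distances are known from statistics \cite{NGK} and from smooth variational principles \cite{CGKPR,BEZ23}; another regularization of $W_2^2$ is given in \cite{BL24}. We cannot work with a single term. Its matrix inequality holds between the evolved measures, while the equation is evaluated at the initial ones. The discrepancy is a commutator with a merely measurable coefficient, and we cannot make it small by taking the time small. The new observation is that \emph{the commutators at widely separated times are almost orthogonal}. Their average is then small, as in the proof of the Banach--Saks theorem.

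\subsection{Notion, main result, and methodology without common noise}
Let $\cI=0$. Test functions are smooth functions of $t$ and of finitely many Fourier coefficients of $\mu$. Sub- and supersolutions are defined by the usual inequalities at local extrema (Definition~\ref{D:visc}). The following is a special case of our results.

\begin{theorem}
Let $h\in C(\cP)$. Let $H$ be continuous, strictly elliptic, and subject to the Crandall--Ishii--Lions structure condition, as in \textbf{H}$(H)$ of Section~\ref{S:eq} with $\lambda>0$. Then every bounded upper semicontinuous subsolution of \eqref{E:intro} with terminal datum $h$ lies below every bounded lower semicontinuous supersolution. There is exactly one solution $u$. The viscosity solutions $V^N$ of
\[
\partial_tV^N+\frac1N\sum_iH\bigl(x_i,\mu_\bx,ND_iV^N,ND^2_{ii}V^N\bigr)=0,\qquad V^N(T,\bx)=h(\mu_\bx),
\]
where $\mu_\bx=\frac1N\sum_i\delta_{x_i}$, satisfy $V^N(t,\bx)-u(t,\mu_\bx)\to0$ uniformly.
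\end{theorem}

The proof has five steps.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
(i) (Trajectories.) Along two heat trajectories, $W_2^2$ is smooth and its potentials satisfy the matrix inequality.

(ii) (Coercivity.) The optimal maps along the trajectories stay close to an optimal coupling of the initial measures, up to an error that the Laplacian absorbs.

(iii) (Time averaging.) By (ii), the commutators are almost orthogonal. Hence \eqref{E:penalty_intro} is a smooth approximate supersolution of the doubled equation.

(iv) (Comparison.) A doubling theorem and (iii) give comparison.

(v) (Existence.) The half-relaxed limits of $V^N$ are semisolutions. By (iv), they coincide.}}
\medskip

\begin{example}
One may take $H=F_0(M)+H_0(x,\mu,p)$. Here $F_0$ is any uniformly elliptic function, and $H_0$ is any continuous function with
\[
|H_0(x,\mu,p)-H_0(y,\nu,p)|\le C(1+|p|)\bigl(|x-y|+W_2(\mu,\nu)\bigr).
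\]
\end{example}

\subsection{Organization of the paper}
Section~\ref{S:setting} constructs the penalty function. Section~\ref{S:eq} states the hypotheses and the notion of solution. Section~\ref{S:comp} proves comparison on the torus and, for Isaacs equations, on $\R^d$. Section~\ref{S:exist} proves existence and convergence of the particle approximations. Section~\ref{S:stab} treats degenerate noise, and Section~\ref{S:games} returns to the game. The appendix verifies the smoothness of the transport cost.

\section{Setting and preliminary results}\label{S:setting}
Functions on $\T$ are identified with periodic functions on $\R^d$. We write $\Sym^n$ for the symmetric $n\times n$ matrices, $M:M'=\sum M_{ij}M'_{ij}$, and $|M|^2=M:M$. A \emph{modulus} is a continuous, concave, non-decreasing function on $[0,\infty)$ that vanishes at $0$. In this section, $C$ denotes constants that depend only on $d$.

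For a random vector $X$ in $\R^d$, let $[X]\in\cP$ be its law modulo $\Z^d$. Put
\[
\cW(\mu,\nu):=\tfrac12W_2^2(\mu,\nu)=\min\bigl\{\tfrac12\E|X-Y|^2:\ [X]=\mu,\ [Y]=\nu\bigr\}.
\]
A minimizer $(X,Y)$ is an \emph{optimal pair}. It satisfies $|X-Y|\le\sqrt d/2$. Probability spaces are enlarged whenever further random variables are needed.

The matrix inequality of the finite-dimensional theory is encoded by the compact convex set $\cC$ of all $(P,Q)\in\Sym^d\times\Sym^d$ such that
\[
P\ge-3I,\qquad Q\le3I,\qquad P\xi\cdot\xi-Q\xi'\cdot\xi'\le3|\xi-\xi'|^2\quad\text{for all }\xi,\xi'\in\R^d.
\]
Such pairs satisfy $-3I\le P\le Q\le3I$.

\subsection{Cylindrical functions and the penalty}
Let $\be=(e_1,\dots,e_n)$ be a vector of real trigonometric polynomials and $\mu(\be):=\int\be\,d\mu$. A function on $\cP\times\cP$ is \emph{cylindrical} if it has the form $\Psi(\mu,\nu)=\Phi(\mu(\be),\nu(\be))$ with $\Phi\in C^2(\R^n\times\R^n)$. At a given point $(\mu,\nu)$ we put
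\[
f:=D_1\Phi\cdot\be,\qquad g:=-D_2\Phi\cdot\be .
\]
Up to constants, $f$ and $-g$ are the first variations of $\Psi$ in $\mu$ and in $\nu$. If $[X]=\mu$, $[Y]=\nu$, and $S,S'$ are bounded random vectors, then
\begin{equation}\label{E:secvar}
\begin{split}
\Psi''(S,S')&:=\frac{d^2}{ds^2}\Big|_{s=0}\Psi([X+sS],[Y+sS'])\\
&=\E\bigl[\nabla^2f(X)S\cdot S-\nabla^2g(Y)S'\cdot S'\bigr]+D^2\Phi\,(w,w')\cdot(w,w'),
\end{split}
\end{equation}
where $w=\E[D\be(X)S]$ and $w'=\E[D\be(Y)S']$.

The rest of this section proves the following result, on which the paper rests.

\begin{proposition}[Penalty function]\label{P:penalty}
For every $\eta>0$ there is a cylindrical function $\Psi$ with $|\Psi-\cW|\le\eta$ on $\cP\times\cP$ and with the following properties. Let $\mu,\nu\in\cP$, and let $(X,Y)$ be any optimal pair. Then
\begin{equation}\label{E:D}
\cD:=1+\int(d-\Delta f)\,d\mu+\int(d+\Delta g)\,d\nu\ \ge1,
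\end{equation}
and the following hold.

(i) There are a random pair $(P,Q)\in\cC$ and a random variable $R$ with $0\le R\le C$ and $\E R\le\eta\cD$ such that
\begin{gather*}
|\nabla f(X)-(X-Y)|\le R,\qquad|\nabla g(Y)-(X-Y)|\le R,\\
\nabla^2f(X)\le P+RI,\qquad\nabla^2g(Y)\ge Q-RI.
\end{gather*}

(ii) For all random vectors $S,S'$ with $|S|,|S'|\le1$,
\[
\Psi''(S,S')\le3\,\E|S-S'|^2+\eta\cD.
\]
\end{proposition}

In (ii), the vectors $S$ and $S'$ may depend on $(X,Y)$ in any way.

\subsection{Heat trajectories and optimal maps}
We use the periodic version of Caffarelli's regularity theory, which is due to Cordero-Erausquin \cite{CE}.

\begin{proposition}[\cite{CE}]\label{P:CE}
Let $\rho_1,\rho_2$ be smooth positive probability densities on $\T$. There is a $\phi\in C^\infty(\T)$, unique up to a constant, such that $\nabla^2\phi<I$ and $\tau:=\id-\nabla\phi$ induces a diffeomorphism of $\T$ that maps $\rho_1$ to $\rho_2$.
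\end{proposition}

Put $\psi(y):=\max_x[\phi(x)-\frac12|x-y|^2]$. By Legendre duality, $\psi$ is smooth and periodic, $\nabla^2\psi>-I$, and $\tau^{-1}=\id+\nabla\psi$. Moreover,
\begin{equation}\label{E:contact}
\phi(x)-\psi(y)\le\tfrac12|x-y|^2\quad\text{on }\R^d\times\R^d,\quad\text{with equality if }y=\tau x.
\end{equation}
It follows that $|\nabla\phi|,|\nabla\psi|\le\sqrt d/2$ and that
\[
\cW(\rho_1,\rho_2)=\int\phi\rho_1-\int\psi\rho_2=\frac12\int|x-\tau x|^2\rho_1 .
\]

Let $G$ be a standard normal vector in $\R^d$, independent of all other random variables. For $r\in(0,1]$, let $\gamma_r$ be the density of $[rG]$. Then $\mu_r:=\gamma_r*\mu$ is the heat trajectory of $\mu$ at time $r^2/2$. We identify it with its smooth positive density.

From now on, fix $\mu,\nu\in\cP$ and an optimal pair $(X,Y)$. Let $\phi_r,\psi_r,\tau_r$ belong to $(\mu_r,\nu_r)$, and put
\[
\cW_r(\mu,\nu):=\cW(\mu_r,\nu_r),\qquad f_r:=\gamma_r*\phi_r,\qquad g_r:=\gamma_r*\psi_r.
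\]
Define $\cD_r$ by \eqref{E:D} with $f_r,g_r$. Both integrands there are non-negative. Since $W_2(\mu,\mu_r)\le r\sqrt d$, we have
\begin{equation}\label{E:WWr}
|\cW-\cW_r|\le dr.
\end{equation}

The Hessians of the potentials are bounded uniformly in $r$ only from one side. We truncate them by the matrix convolutions familiar from \cite{CIL}:
\begin{align*}
P_r(x)\xi\cdot\xi&:=\max_{z}\bigl[\nabla^2\phi_r(x)z\cdot z-3|z-\xi|^2\bigr],\\
Q_r(y)\xi'\cdot\xi'&:=\min_{z'}\bigl[\nabla^2\psi_r(y)z'\cdot z'+3|z'-\xi'|^2\bigr].
\end{align*}
Then
\begin{equation}\label{E:trunc}
\nabla^2\phi_r\le P_r,\qquad\nabla^2\psi_r\ge Q_r,\qquad(P_r(x),Q_r(\tau_rx))\in\cC\quad\text{for all }x.
\end{equation}
Indeed, the choice $(z,z')=(\xi,\xi')$ gives the first two claims, and $z=z'=0$ gives $P_r\ge-3I$ and $Q_r\le3I$. The remaining inequality follows from the second-order condition in \eqref{E:contact}:
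\[
\nabla^2\phi_r(x)z\cdot z-\nabla^2\psi_r(\tau_rx)z'\cdot z'\le|z-z'|^2\le3\bigl(|z-\xi|^2+|\xi-\xi'|^2+|\xi'-z'|^2\bigr).
\]

\subsection{A coercivity estimate}
The next lemma shows that $\tau_r$ nearly maps $X+rG$ to $Y$, unless $\cD_r$ is large.

\begin{lemma}\label{L:coercive}
There is a function $\omega_0$, depending only on $d$, with $\omega_0(r)\to0$ as $r\downarrow0$ and
\[
4\sqrt d\,r+\E|\nabla\phi_r(X+rG)-(X-Y)|+\E|\nabla\psi_r(Y+rG)-(X-Y)|\le\omega_0(r)\,\cD_r.
\]
\end{lemma}

\begin{proof}
We estimate the term with $\phi_r$. The other term follows by interchanging $(\mu,X,\phi_r)$ and $(\nu,Y,-\psi_r)$.

Put $o(x):=(\E|\nabla\phi_r(x+rG)-\nabla f_r(x)|^2)^{1/2}$. The Gaussian $L^1$ Poincar\'e inequality \cite{Pi} states that $\E|F(G)-\E F(G)|\le\sqrt{\pi/2}\,\E|\nabla F(G)|$ for Lipschitz $F:\R^d\to\R$. Since $|\nabla\phi_r|\le C$ and $|\nabla^2\phi_r|\le\sqrt d+\tr(I-\nabla^2\phi_r)$, it gives $o(x)^2\le Cr(1+d-\Delta f_r(x))$. Hence
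\begin{equation}\label{E:osc}
\E\,o(X)\le C\sqrt{r\cD_r}.
\end{equation}

Let $k\ge1$ and $|z|\le kr$. Shifting the Gaussian measure, we have
\[
\nabla f_r(x+z)-\nabla f_r(x)=\E\Bigl[\bigl(\nabla\phi_r(x+rG)-\nabla f_r(x)\bigr)\exp\Bigl(\frac{G\cdot z}r-\frac{|z|^2}{2r^2}\Bigr)\Bigr].
\]
By the Cauchy--Schwarz inequality, this vector has length at most $e^{k^2/2}o(x)$. Thus
\begin{equation}\label{E:lower}
f_r(x+z)-f_r(x)\ge\nabla f_r(x)\cdot z-|z|\,e^{k^2/2}o(x).
\end{equation}

On the other hand, averaging \eqref{E:contact} gives $f_r(x)-g_r(y)\le\frac12|x-y|^2$ for all $x,y$. So $\Gamma:=\frac12|X-Y|^2-f_r(X)+g_r(Y)$ is non-negative, and $\E\Gamma=\cW-\cW_r\le dr$ by \eqref{E:WWr}. The same inequality at $(X+z,Y)$ reads
\begin{equation}\label{E:upper}
f_r(X+z)-f_r(X)\le\Gamma+(X-Y)\cdot z+\tfrac12|z|^2.
\end{equation}
Take $z$ of length $kr$ in the direction of $\nabla f_r(X)-(X-Y)$. Then \eqref{E:lower} and \eqref{E:upper} yield
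\[
|\nabla f_r(X)-(X-Y)|\le\frac\Gamma{kr}+\frac{kr}2+e^{k^2/2}o(X).
\]
Also $\E|\nabla\phi_r(X+rG)-\nabla f_r(X)|\le\E\,o(X)$. By \eqref{E:osc} and $\cD_r\ge1$, the lemma holds with $\omega_0(r):=C\inf_{k\ge1}(k^{-1}+kr+e^{k^2/2}\sqrt r)$.
\end{proof}

\subsection{Commutators and their time averages}
For a bounded random variable $Z$, put
\[
\E_xZ:=\frac{\E[Z\gamma_r(x-X)]}{\mu_r(x)},\qquad\E'_yZ:=\frac{\E[Z\gamma_r(y-Y)]}{\nu_r(y)}.
\]
These smooth functions are the conditional expectations of $Z$ given $X+rG=x$ and given $Y+rG=y$ in $\T$. Their dependence on $r$ is suppressed. The \emph{commutator} is
\[
\cK_r(Z):=\int_\T\bigl|\E_xZ-\E'_{\tau_rx}Z\bigr|\,\mu_r(dx).
\]
For a vector or a matrix $Z$, we sum over the entries.

Given $J\in\mathbb N$, choose $1/J\ge r_1>\dots>r_J>0$ successively so that
\begin{equation}\label{E:scales}
\omega_0(r_1)\le\frac1J,\qquad\omega_0(r_j)\le\frac{r_{j-1}}J\quad(2\le j\le J).
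\end{equation}
This choice depends only on $d$ and $J$. Put $\bar\cD:=\frac1J\sum_j\cD_{r_j}$.

\begin{lemma}\label{L:average}
If $Z$ is a real random variable with $|Z|\le1$, then
\[
\frac1J\sum_{j=1}^J\cK_{r_j}(Z)\le\sqrt{6/J}\;\bar\cD.
\]
\end{lemma}

\begin{proof}
Fix $j$, and write $r=r_j$ and $\tau=\tau_r$. Let $\zeta(x)$ be the sign of $\E_xZ-\E'_{\tau x}Z$. Since $\tau$ maps $\mu_r$ to $\nu_r$,
\[
\cK_r(Z)=\E[Z\chi_j(X,Y)],\qquad\chi_j(x,y):=\gamma_r*\zeta(x)-\gamma_r*(\zeta\circ\tau^{-1})(y).
\]
The function $\chi_j$ is periodic, bounded by $2$, and $r_j^{-1}$-Lipschitz in each variable.

Let $i<j$, $X':=X+rG$, and $Y':=Y+rG$. By the independence of $G$,
\[
\E[\chi_i\chi_j(X,Y)]=\E[\chi_i(X,Y)\,\zeta(X')]-\E[\chi_i(X,Y)\,\zeta(\tau^{-1}Y')].
\]
Replace the argument of $\chi_i$ by $(X',\tau X')$ in the first term and by $(\tau^{-1}Y',Y')$ in the second. These two pairs have the same law on $\T\times\T$, so the two terms then cancel. To bound the error of the replacement, note that
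\begin{align*}
\tau X'-Y&=rG+(X-Y)-\nabla\phi_r(X'),\\
\tau^{-1}Y'-X&=rG-(X-Y)+\nabla\psi_r(Y').
\end{align*}
Thus Lemma~\ref{L:coercive} and \eqref{E:scales} give
\[
|\E[\chi_i\chi_j(X,Y)]|\le r_i^{-1}\omega_0(r_j)\cD_{r_j}\le\cD_{r_j}/J.
\]
Consequently,
\[
\E\Bigl|\frac1J\sum_j\chi_j(X,Y)\Bigr|^2\le\frac4J+\frac2{J^2}\sum_j\cD_{r_j}\le\frac6J\,\bar\cD.
\]
The Cauchy--Schwarz inequality and $\bar\cD\ge1$ finish the proof.
\end{proof}

The commutator also controls the second variation $\cW_r''$, which is defined by the first line of \eqref{E:secvar}.

\begin{lemma}\label{L:second}
If $|S|,|S'|\le1$, then
\[
\cW_r''(S,S')\le3\,\E|S-S'|^2+C\,\cK_r(S')+C\,\cK_r(S'\otimes S').
\]
\end{lemma}

\begin{proof}
Put $\bar S(x):=\E_xS$ and $\bar S'(y):=\E'_yS'$. Write $\Cov_x$ and $\Cov'_y$ for the conditional covariance matrices. For small $|s|$, consider two smooth curves of pairs of smooth densities:
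\begin{align*}
c(s)&:=\bigl([X+sS+rG],\,[Y+sS'+rG]\bigr),\\
\bar c(s)&:=\bigl((\id+s\bar S)_\#\mu_r,\,(\id+s\bar S')_\#\nu_r\bigr).
\end{align*}
At $s=0$ they have the same value and the same derivative $-(\dv(\bar S\mu_r),\dv(\bar S'\nu_r))$. By Lemma~\ref{L:smooth}, $\cW$ is of class $C^2$ near $(\mu_r,\nu_r)$, with derivative $(\phi_r,-\psi_r)$ at that point. The second derivative of $\cW$ therefore cancels in the difference
\[
(\cW\circ c)''(0)-(\cW\circ\bar c)''(0)=\int\nabla^2\phi_r:\Cov_xS\,d\mu_r-\int\nabla^2\psi_r:\Cov'_yS'\,d\nu_r.
\]
Furthermore,
\[
\cW(\bar c(s))\le\frac12\int\bigl|x-\tau_rx+s\bigl(\bar S(x)-\bar S'(\tau_rx)\bigr)\bigr|^2\mu_r(dx),
\]
with equality at $s=0$. Hence $(\cW\circ\bar c)''(0)\le\int|\bar S-\bar S'\circ\tau_r|^2d\mu_r$. Covariance matrices are non-negative, so \eqref{E:trunc} gives
\[
\cW_r''(S,S')\le\int\Bigl[|\E_xS-\E'_{\tau_rx}S'|^2+P_r(x):\Cov_xS-Q_r(\tau_rx):\Cov'_{\tau_rx}S'\Bigr]\mu_r(dx).
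\]
All quantities in the bracket are bounded by $C$. Replacing $\E'_{\tau_rx}$ by $\E_x$ throughout thus costs at most $C\cK_r(S')+C\cK_r(S'\otimes S')$. After the replacement, the inclusion in \eqref{E:trunc} bounds the bracket by
\[
|\E_x(S-S')|^2+3\tr\Cov_x(S-S')\le3\,\E_x|S-S'|^2 .
\]
Integrate against $\mu_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:penalty}]
First let $\Psi,f,g$ be the averages over $j$ of $\cW_{r_j},f_{r_j},g_{r_j}$, so that $\cD=\bar\cD$. We verify all estimates with $\eta=CJ^{-1/2}$. The bound on $|\Psi-\cW|$ follows from \eqref{E:WWr}. Part (ii) follows from Lemmas~\ref{L:average} and~\ref{L:second}.

For (i), put
\[
\bar P:=\frac1J\sum_j\gamma_{r_j}*P_{r_j}(X),\qquad\bar Q:=\frac1J\sum_j\gamma_{r_j}*Q_{r_j}(Y).
\]
By \eqref{E:trunc}, $\nabla^2f(X)\le\bar P$ and $\nabla^2g(Y)\ge\bar Q$. Let $(P,Q)$ be the Eu\-clid\-e\-an projection of $(\bar P,\bar Q)$ onto $\cC$. Write $(\bar P-P,\bar Q-Q)=R_0\Lambda$, where $R_0\le C$ is the distance to $\cC$ and $\Lambda=(\Lambda_1,\Lambda_2)$ is a unit vector, or $0$ if $R_0=0$. With the support function $\mathsf s$ of $\cC$,
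\[
R_0=\Lambda_1:\bar P+\Lambda_2:\bar Q-\mathsf s(\Lambda).
\]
For each $r=r_j$, the inclusion in \eqref{E:trunc} gives
\begin{align*}
\E\bigl[\Lambda_1:\gamma_r*P_r(X)+\Lambda_2:\gamma_r*Q_r(Y)\bigr]
&=\int\bigl[\E_x\Lambda_1:P_r(x)+\E'_{\tau_rx}\Lambda_2:Q_r(\tau_rx)\bigr]\mu_r(dx)\\
&\le\E\,\mathsf s(\Lambda)+C\,\cK_r(\Lambda_2).
\end{align*}
By Lemma~\ref{L:average}, $\E R_0\le CJ^{-1/2}\cD$. Now take
\[
R:=R_0+|\nabla f(X)-(X-Y)|+|\nabla g(Y)-(X-Y)|.
\]
The last two terms are bounded by $C$. By Jensen's inequality, Lemma~\ref{L:coercive}, and \eqref{E:scales}, their sum has mean at most $\cD/J$. This proves (i).

Finally, keep $J$ fixed and replace each $\cW_{r_j}$ by a cylindrical approximation from Lemma~\ref{L:cyl}. This preserves $\cD\ge1$ and changes all quantities in the statement by arbitrarily small amounts, uniformly in $(X,Y,S,S')$. After adding a small constant to $R$, the estimates hold with $2CJ^{-1/2}$. Choose $J$ large.
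\end{proof}

\section{Hamilton--Jacobi equations on the Wasserstein space}\label{S:eq}
Our terminal-value problem is
\begin{equation}\tag{TVP}\label{E:TVP}
\partial_tu+\cF u=0\quad\text{in }(0,T)\times\cP,\qquad u(T,\cdot)=h,
\end{equation}
where $\cF u:=\int H(x,\mu,\partial_\mu u,\partial_x\partial_\mu u)\,d\mu+\cI u$. The following hypotheses are in force throughout.

\textbf{H}$(h)$: The function $h:\cP\to\R$ is continuous.

\textbf{H}$(H)$: (i) The function $H:\T\times\cP\times\R^d\times\Sym^d\to\R$ is continuous.

(ii) There is a $\lambda\ge0$ such that $H(x,\mu,p,M+M')\ge H(x,\mu,p,M)+\lambda\tr M'$ whenever $M'\ge0$.

(iii) There is a modulus $\omega_H$ such that, for all $\alpha\ge1$, $x,y\in\R^d$, $\mu,\nu\in\cP$, and $(P,Q)\in\cC$, with $\varrho:=|x-y|+W_2(\mu,\nu)$,
\[
H(x,\mu,\alpha(x-y),\alpha P)-H(y,\nu,\alpha(x-y),\alpha Q)\le\omega_H(\alpha\varrho^2+\varrho).
\]

\textbf{H}$(\cI)$: The sets $A$ and $B$ are compact metric spaces. The functions $\ell$, $\beta$, $\sigma$, $\sigma^0$ are continuous on $\T\times\cP\times A\times B$, with values in $\R$, $\R^d$, $\R^{d\times d_1}$, $\R^{d\times d_0}$. The last three are Lipschitz in $(x,\mu)$, uniformly in $(a,b)$.

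For a probability measure $m$ on $\T\times A\times B$ with first marginal $\mu$, and with the notation $z=(x,a,b)$, put
\begin{align*}
\cL^mu&:=\int\Bigl[\ell+\beta\cdot\partial_\mu u+\tfrac12(\sigma\sigma^\top+\sigma^0\sigma^{0\top}):\partial_x\partial_\mu u\Bigr]dm\\
&\qquad+\frac12\iint\sigma^0(z,\mu)\sigma^0(z',\mu)^\top:\partial^2_\mu u(x,x')\,m(dz)\,m(dz').
\end{align*}
We say that a measure \emph{lies over} its marginals, and we define
\[
\cI u(t,\mu):=\inf_{m_1}\sup_m\cL^mu.
\]
Here $m_1$ runs through the measures on $\T\times A$ over $\mu$, and $m$ through the measures on $\T\times A\times B$ over $m_1$.

\begin{remark}\label{R:hyp}
(i) Without $\mu$, condition \textbf{H}$(H)$(iii) is the structure condition \cite[(3.14)]{CIL}. If $\sigma^0$ does not depend on $(a,b)$, then $\inf\sup$ amounts to a pointwise $\min_a\max_b$ under the integral.

(ii) Suppose that $\sigma\sigma^\top\ge4\kappa I$ for some $\kappa>0$. Replacing $\sigma$ by the Lipschitz matrix $(\sigma\sigma^\top-2\kappa I)^{1/2}$ and $H$ by $H+\kappa\tr M$ does not change $\cF$. So we may then assume that $\lambda>0$.
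\end{remark}

\subsection{Viscosity solutions}
A \emph{test function} has the form $\varphi(t,\mu)=\Phi(t,\mu(\be))$ with $\Phi\in C^{1,2}(\R\times\R^n)$. Its derivatives are
\begin{gather*}
\partial_\mu\varphi(x)=\sum_k\Phi_k\nabla e_k(x),\qquad\partial_x\partial_\mu\varphi(x)=\sum_k\Phi_k\nabla^2e_k(x),\\
\partial_\mu^2\varphi(x,x')=\sum_{k,l}\Phi_{kl}\nabla e_k(x)\otimes\nabla e_l(x').
\end{gather*}
Hence $\cF\varphi(t,\mu)=F^\be(\mu,D\Phi,D^2\Phi)$ for a function $F^\be$ on $\cP\times\R^n\times\Sym^n$. The matrix argument $M$ of $F^\be$ enters only through the double integral, which equals
\begin{equation}\label{E:wk}
\frac12\sum_kMw_k\cdot w_k,\qquad w_k:=\int D\be(x)\,\sigma^0_k\,dm.
\end{equation}
Here $\sigma^0_k$ is the $k$th column of $\sigma^0$. In particular, $F^\be$ is uniformly Lipschitz in $M$.

The function $F^\be$ is also continuous. Indeed, $\cL^m\varphi$ is continuous in $m$. If $m_1$ and $m_1'$ are close in Wasserstein distance, then, by gluing, each measure over $m_1$ is equally close to one over $m_1'$. So $\sup_m\cL^m\varphi$ is continuous in $m_1$, and the same argument applies to the infimum.

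\begin{definition}\label{D:visc}
A bounded upper semicontinuous function $u$ on $(0,T]\times\cP$ is a \emph{subsolution} of \eqref{E:TVP} if $u(T,\cdot)\le h$ and if, for every test function $\varphi$, we have $\partial_t\varphi+\cF\varphi\ge0$ at each local maximum point of $u-\varphi$ with $t<T$. \emph{Supersolutions} are defined with lower semicontinuity, local minima, and the reverse inequalities. A \emph{solution} is both.
\end{definition}

\section{Comparison}\label{S:comp}
We recall the parabolic Crandall--Ishii lemma, with time reversed.

\begin{lemma}[{\cite[Theorem~8.3]{CIL}}]\label{L:CI}
Let $O\subset\R^n$ be locally compact, let $u_1$ and $-u_2$ be upper semicontinuous on $(0,T)\times O$, and let $\Phi\in C^{1,2}((0,T)\times\R^{2n})$. Suppose that $u_1(t,x)-u_2(t,y)-\Phi(t,x,y)$ has a maximum point. Assume that the time components of the parabolic superjets of $u_1$ are bounded below, and those of the subjets of $u_2$ are bounded above, whenever the other components stay bounded. Let $\eps>0$, and let $\mathbb A$ be the Hessian of $\Phi$ in $(x,y)$ at the maximum point. Then, at that point, there are $(c,D_x\Phi,M)$ in the closed superjet of $u_1$ and $(c',-D_y\Phi,M')$ in the closed subjet of $u_2$ such that $c-c'=\partial_t\Phi$ and
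\[
-(\eps^{-1}+\|\mathbb A\|)I\le\diag(M,-M')\le\mathbb A+\eps\mathbb A^2.
\]
\end{lemma}

For a cylindrical function $\Psi(\mu,\nu)=\Phi(\mu(\be),\nu(\be))$, define the \emph{doubled operator}
\[
\cF_2\Psi(\mu,\nu):=\sup\bigl\{F^\be(\mu,D_1\Phi,M)-F^\be(\nu,-D_2\Phi,M'):\ \diag(M,-M')\le D^2\Phi\bigr\}.
\]

\begin{theorem}[Doubling theorem]\label{T:doubling}
Let $u$ be a subsolution and $v$ a supersolution of \eqref{E:TVP}. Let $\Psi$ be cylindrical and $\theta,\eps>0$. Suppose that
\[
u(t,\mu)-v(t,\nu)-\Psi(\mu,\nu)-\theta/t
\]
attains its maximum over $(0,T]\times\cP\times\cP$ at a point with $t<T$. Then it has a maximum point at which $\cF_2\Psi(\mu,\nu)\ge\theta/T^2-\eps$.
\end{theorem}

\begin{proof}
The set $O:=\{\mu(\be):\mu\in\cP\}$ is compact. For $y\in O$, put
\[
u_1(t,y):=\max_{\mu(\be)=y}u(t,\mu),\qquad u_2(t,y):=\min_{\nu(\be)=y}v(t,\nu).
\]
By compactness of $\cP$, the functions $u_1$ and $-u_2$ are upper semicontinuous.

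Every element $(c,p,M)$ of the superjet of $u_1$ at $(t,y)$ is realized by a $C^{1,2}$ function that touches $u_1$ from above. Composing it with $\mu\mapsto\mu(\be)$, we obtain $c+F^\be(\mu,p,M)\ge0$ for each $\mu$ that attains $u_1(t,y)$. For an element of the closed superjet, the same inequality holds for some such $\mu$. This follows from the compactness of $\cP$, the semicontinuity of $u$, and the continuity of $F^\be$. The corresponding statements hold for $u_2$.

Thus Lemma~\ref{L:CI} applies to $\Phi+\theta/t$. For each $\eps'>0$, it gives a maximum point $(t,\mu,\nu)$ and matrices with $\diag(M,-M')\le D^2\Phi+\eps'I$ such that
\[
\theta/t^2\le F^\be(\mu,D_1\Phi,M)-F^\be(\nu,-D_2\Phi,M').
\]
Replace $(M,M')$ by $(M-\eps'I,M'+\eps'I)$, and use that $F^\be$ is Lipschitz in $M$.
\end{proof}

\begin{lemma}\label{L:doubled}
Let $\lambda>0$. There is a modulus $\omega$ with the following property. For all $\alpha\ge1$ and $\delta>0$, and for all sufficiently small $\eta$, the function $\Psi$ of Proposition~\ref{P:penalty} satisfies
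\[
\cF_2(\alpha\Psi)\le\omega(\alpha W_2^2+W_2)+\delta\qquad\text{on }\cP\times\cP.
\]
\end{lemma}

\begin{proof}
Fix $\mu,\nu$, an optimal pair $(X,Y)$, and matrices with $\diag(M,-M')\le\alpha D^2\Phi$. We use the notation of Proposition~\ref{P:penalty}. The random variable $\varrho:=|X-Y|+W_2$ satisfies $\E\varrho\le2W_2$ and $\E\varrho^2\le4W_2^2$.

\emph{Step 1: the term with $H$.} Put
\[
\mathcal E:=\E\bigl[\tr(P+RI-\nabla^2f(X))+\tr(\nabla^2g(Y)-Q+RI)\bigr].
\]
Both matrices are non-negative, and $\tr(P-Q)\ge-6d$. Hence
\begin{equation}\label{E:ED}
\mathcal E\ge0,\qquad\cD\le\mathcal E+1+8d.
\end{equation}
By \textbf{H}$(H)$(ii), the contribution of $H$ to the difference that defines $\cF_2(\alpha\Psi)$ is at most
\[
\E\bigl[H(X,\mu,\alpha\nabla f(X),\alpha(P+RI))-H(Y,\nu,\alpha\nabla g(Y),\alpha(Q-RI))\bigr]-\lambda\alpha\mathcal E.
\]
The arguments of $H$ now lie in a compact set that depends only on $\alpha$ and $d$. By uniform continuity, replacing the last two arguments by $(\alpha(X-Y),\alpha P)$ and by $(\alpha(X-Y),\alpha Q)$ costs at most $\delta/2+K_1R$, where $K_1$ depends only on $H$, $\alpha$, and $\delta$. By \textbf{H}$(H)$(iii) and Jensen's inequality, the contribution is at most
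\begin{equation}\label{E:step1}
\omega_H(4\alpha W_2^2+2W_2)+\delta/2+K_1\eta\cD-\lambda\alpha\mathcal E.
\end{equation}

\emph{Step 2: the term with $\cI$.} Given $m_1'$ over $\nu$, choose a random element $a$ such that $(Y,a)$ has law $m_1'$. Let $m_1$ be the law of $(X,a)$. Given $m$ over $m_1$, choose $b$ such that $(X,a,b)$ has law $m$. Then the law of $(Y,a,b)$ lies over $m_1'$. It therefore suffices to compare the two linear operators for an arbitrary common random pair $(a,b)$.

Evaluate unprimed coefficients at $(X,\mu,a,b)$ and primed ones at $(Y,\nu,a,b)$. Let $\varsigma$ be an independent symmetric random sign. For directions of the form $(\varsigma S,\varsigma S')$, the last term in \eqref{E:secvar} vanishes. By \eqref{E:secvar} and \eqref{E:wk}, the difference of the two linear operators is at most
\begin{multline*}
\E\bigl[\ell-\ell'+\alpha\beta\cdot\nabla f(X)-\alpha\beta'\cdot\nabla g(Y)\bigr]\\
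+\frac\alpha2\sum_k\Psi''(\varsigma\sigma_k,\varsigma\sigma_k')+\frac\alpha2\sum_k\Psi''(\sigma^0_k,\sigma^{0\prime}_k).
\end{multline*}
The coefficients are bounded, and $\Psi''$ is homogeneous of degree two. So Proposition~\ref{P:penalty} bounds this expression by
\begin{equation}\label{E:step2}
\E\Bigl[\ell-\ell'+\alpha(\beta-\beta')\cdot(X-Y)+\frac{3\alpha}2\bigl(|\sigma-\sigma'|^2+|\sigma^0-\sigma^{0\prime}|^2\bigr)\Bigr]+K_2\alpha\eta\cD.
\end{equation}
The expectation is at most $\omega_\ell(2W_2)+K_2\alpha W_2^2$. Here $\omega_\ell$ is a modulus of continuity of $\ell$, and $K_2$ depends only on the data.

\emph{Step 3.} Add \eqref{E:step1} and \eqref{E:step2}. By \eqref{E:ED}, we have $(K_1+K_2\alpha)\eta\cD-\lambda\alpha\mathcal E\le\delta/2$ as soon as $\eta$ is small in terms of $\alpha$, $\delta$, and the data.
\end{proof}

\begin{theorem}[Comparison I]\label{T:comp}
Let $\lambda>0$. If $u$ is a subsolution and $v$ is a supersolution of \eqref{E:TVP}, then $u\le v$ on $(0,T]\times\cP$.
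\end{theorem}

\begin{proof}
Otherwise $M_0:=\max_{t,\mu}[u(t,\mu)-v(t,\mu)-\theta/t]>0$ for some $\theta>0$. For $\alpha\in\mathbb N$, take $\Psi_\alpha$ from Proposition~\ref{P:penalty}, with $\eta\le\alpha^{-2}$ so small that Lemma~\ref{L:doubled} holds for $\delta=1/\alpha$. Let $(t_\alpha,\mu_\alpha,\nu_\alpha)$ be any maximum point of $u(t,\mu)-v(t,\nu)-\alpha\Psi_\alpha(\mu,\nu)-\theta/t$. Then
\begin{equation}\label{E:max}
M_0-2/\alpha+\alpha\cW(\mu_\alpha,\nu_\alpha)\le u(t_\alpha,\mu_\alpha)-v(t_\alpha,\nu_\alpha)-\theta/t_\alpha.
\end{equation}
Hence $t_\alpha$ stays away from $0$, and $\cW(\mu_\alpha,\nu_\alpha)\to0$. By compactness and semicontinuity, the upper limit of the right-hand side of \eqref{E:max} is at most $M_0$. Therefore $\alpha\cW(\mu_\alpha,\nu_\alpha)\to0$. Moreover, each limit point $(t,\mu,\mu)$ satisfies $u(t,\mu)>v(t,\mu)$, so that $t_\alpha<T$ for large $\alpha$.

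These conclusions hold for every choice of maximum points. For large $\alpha$, choose them by Theorem~\ref{T:doubling} with $\eps=1/\alpha$. Then
\[
\theta/T^2\le\omega\bigl(\alpha W_2^2(\mu_\alpha,\nu_\alpha)+W_2(\mu_\alpha,\nu_\alpha)\bigr)+2/\alpha\to0,
\]
which is a contradiction.
\end{proof}

Large tori give a corresponding result on $\R^d$. Let $\cP_2$ be the set of probability measures on $\R^d$ with finite second moment $\mathsf m_2(\mu)$, equipped with the distance $W_1$. In Definition~\ref{D:visc} we now use the test functions $\varphi+c(t)\mathsf m_2$, where $c\in C^1(\R)$ and $\varphi$ is as before, except that $\be$ may have any period $L\ge1$.

\begin{theorem}[Comparison II]
Replace $(\T,\cP,W_2)$ by $(\R^d,\cP_2,W_1)$. Let $H=\lambda\tr M$ with $\lambda>0$. Let $\ell,\beta,\sigma,\sigma^0$ be bounded, uniformly continuous, and Lipschitz in $(x,\mu)$ uniformly in $(a,b)$. Then every subsolution $u$ lies below every supersolution $v$.
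\end{theorem}

\begin{proof}
Put $K:=2d\lambda+\sup(|\beta|^2+|\sigma|^2+|\sigma^0|^2)$. Then $|\cF(\varphi+c\,\mathsf m_2)-\cF\varphi|\le|c|(K+\mathsf m_2)$. So, for $\kappa>0$, the functions
\[
u_\kappa:=u-\kappa e^{T-t}(K+\mathsf m_2),\qquad v_\kappa:=v+\kappa e^{T-t}(K+\mathsf m_2)
\]
satisfy the viscosity inequalities for the test functions with $c=0$. It suffices to prove $u_\kappa\le v_\kappa$.

The sublevel sets of $\mathsf m_2$ are compact in $\cP_2$. Each value $\mu(\be)$ is attained by a measure supported in one period cell. Hence the functions $u_1,u_2$ formed from $u_\kappa,v_\kappa$ are bounded, and the extrema that define them are attained in a compact set. So the proof of Theorem~\ref{T:doubling} applies to $u_\kappa$ and $v_\kappa$.

By scaling, Proposition~\ref{P:penalty} holds on the torus of side $L$, with $C$ depending on $L$. We repeat the proof of Theorem~\ref{T:comp}, applying $\Psi_\alpha$ to the projections of $\mu,\nu$ onto the torus of side $L=\alpha^2$. Let $W$ be the quadratic Wasserstein distance of these projections. By \eqref{E:max}, maximum points satisfy $\mathsf m_2(\mu)+\mathsf m_2(\nu)\le C_\kappa$, where $C_\kappa$ denotes constants independent of $\alpha$.

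Choose $X$ and $\tilde Y$ with laws $\mu$ and $\nu$ whose projections are optimally coupled. Let $Y\in\tilde Y+L\Z^d$ be closest to $X$. Then $(X,Y)$ is an optimal pair, $|X-Y|\le|X-\tilde Y|$, and $Y=\tilde Y$ outside the event $\Omega_L:=\{|X|+|\tilde Y|\ge L/2\}$. By Chebyshev's inequality,
\[
\E\bigl[(1+|X-\tilde Y|)\mathbf 1_{\Omega_L}\bigr]\le C_\kappa/L,\qquad\text{and so}\qquad W_1(\mu,\nu)\le W+C_\kappa/L.
\]
Step~1 of Lemma~\ref{L:doubled} is unchanged. In Step~2, the primed coefficients are evaluated at $(\tilde Y,\nu,a,b)$. Splitting according to $\Omega_L$, we bound the expectation in \eqref{E:step2} by $K_2(W+\alpha W^2)+C_\kappa\alpha/L$. Since $\alpha/L\to0$, and since $W\to0$ forces $W_1\to0$, we reach the same contradiction.
\end{proof}

\section{Existence and uniqueness}\label{S:exist}
We return to the torus. For $\bx\in(\R^d)^N$, let $\mu_\bx\in\cP$ be the empirical measure, and put $\|\bx\|^2:=\frac1N\sum_i|x_i|^2$. Then $W_2(\mu_\bx,\mu_\by)\le\|\bx-\by\|$. The $N$-particle problem is
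\begin{equation}\tag{TVP $N$}\label{E:TVPN}
\partial_tV+\cF^NV=0\quad\text{in }(0,T)\times\T^N,\qquad V(T,\bx)=h(\mu_\bx),
\end{equation}
where
\begin{multline*}
\cF^NV:=\frac1N\sum_iH(x_i,\mu_\bx,ND_iV,ND^2_{ii}V)\\
+\min_{\mathbf a\in A^N}\max_{\mathbf b\in B^N}\Bigl\{\sum_i\Bigl[\frac{\ell_i}N+\beta_i\cdot D_iV+\frac12\sigma_i\sigma_i^\top:D^2_{ii}V\Bigr]+\frac12\sum_{i,j}\sigma^0_i\sigma_j^{0\top}:D^2_{ij}V\Bigr\}.
\end{multline*}
In this formula, an index $i$ on a coefficient means evaluation at $(x_i,\mu_\bx,a_i,b_i)$. The three lemmas of this section allow $\lambda=0$.

\begin{lemma}\label{L:consistent}
Let $\varphi$ be a test function and $\varphi^N(t,\bx):=\varphi(t,\mu_\bx)$. Then $\cF^N\varphi^N(t,\bx)-\cF\varphi(t,\mu_\bx)\to0$ uniformly on $[0,T]\times\T^N$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{E:proj}
D_i\varphi^N=\frac1N\partial_\mu\varphi(x_i),\qquad D^2_{ij}\varphi^N=\frac{\delta_{ij}}N\partial_x\partial_\mu\varphi(x_i)+\frac1{N^2}\partial^2_\mu\varphi(x_i,x_j).
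\end{equation}
This settles the term with $H$. It also shows that the expression in braces equals $\cL^m\varphi+O(1/N)$, where $m$ is the empirical measure of $(x_i,a_i,b_i)_i$.

The maps $m\mapsto\cL^m\varphi$ and $m_1\mapsto\sup_m\cL^m\varphi$ are uniformly continuous. It thus remains to see that the empirical measures are asymptotically dense among the admissible ones, uniformly in $\bx$ and $\mathbf a$. Let $m_1$ lie over $\mu_\bx$. Draw the $a_i$ independently from the conditional laws of $m_1$ given $x=x_i$. For a continuous $k$ with $|k|\le1$, the average $\frac1N\sum_ik(x_i,a_i)$ has mean $m_1(k)$ and variance at most $1/N$. Metrize weak convergence by $\sum_{l\ge1}2^{-l}|m_1(k_l)-m_1'(k_l)|$, with a dense sequence $(k_l)$ of such functions. Then some $\mathbf a$ has an empirical measure within $N^{-1/2}$ of $m_1$. The same argument applies to $\mathbf b$, given $(\bx,\mathbf a)$.
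\end{proof}

\begin{lemma}\label{L:finite}
There is a modulus $\varpi$, independent of $N$, with the following property. Let $\kappa,\kappa'\ge0$. Let $V$ be a bounded viscosity subsolution of \eqref{E:TVPN} with $H+\kappa\tr M$ in place of $H$, and let $V'$ be a bounded viscosity supersolution with $H+\kappa'\tr M$. Then $V-V'\le\varpi(|\kappa-\kappa'|)$.
\end{lemma}

\begin{proof}
Let $(\mathbb P,\mathbb Q)$ belong to the analogue of $\cC$ in dimension $Nd$. Its diagonal blocks belong to $\cC$. Let $\alpha\ge1$ and $\varrho:=\|\bx-\by\|$. Evaluate the first Hamiltonian at $(\bx,\frac\alpha N(\bx-\by),\frac\alpha N\mathbb P)$ and the second at $(\by,\frac\alpha N(\bx-\by),\frac\alpha N\mathbb Q)$. By the hypotheses and Jensen's inequality, their difference is at most
\[
\omega_1(\alpha\varrho^2+\varrho)+3d\alpha|\kappa-\kappa'|,
\]
with a modulus $\omega_1$ that is independent of $N$. Given $\delta>0$, choose $K$ with $\omega_1(s)\le\delta+Ks$ for all $s$. The first term is then at most $\delta+2K\alpha\varrho^2+K/\alpha$.

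Let $\alpha_0\ge1$ and $\theta>0$. Put $\alpha(t):=\alpha_0e^{4K(T-t)}$ and $c:=\delta+K/\alpha_0+3d\alpha(0)|\kappa-\kappa'|$. By periodicity, the function
\[
V(t,\bx)-V'(t,\by)-\tfrac12\alpha(t)\|\bx-\by\|^2-c(T-t)-\theta/t
\]
attains its maximum. If this happens for $t<T$, then Lemma~\ref{L:CI} with $\eps=N/\alpha(t)$ provides matrices as above, and we obtain $0\le-\theta/t^2$. So it happens for $t=T$. Letting $\theta\downarrow0$, we get
\[
V-V'\le cT+\sup_{s\ge0}\bigl[\omega_h(s)-\alpha_0s^2/2\bigr],
\]
where $\omega_h$ is a modulus of continuity of $h$. The infimum of the right-hand side over $\delta$ and $\alpha_0$ is a modulus in $|\kappa-\kappa'|$.
\end{proof}

For $\kappa=\kappa'$, this is a comparison principle for \eqref{E:TVPN}. By the Stone--Weierstrass theorem, for each $\eps>0$ there is a time-independent test function $h_\eps$ with $|h-h_\eps|\le\eps$. By \eqref{E:proj}, the functions $h_\eps(\mu_\bx)\pm(\eps+C_\eps(T-t))$ are classical super- and subsolutions for a constant $C_\eps$ independent of $N$. Perron's method \cite[Sections~4 and~8]{CIL} now gives a unique continuous viscosity solution $V^N$ of \eqref{E:TVPN}, and
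\begin{equation}\label{E:barrier}
|V^N(t,\bx)-h(\mu_\bx)|\le2\eps+C_\eps(T-t).
\end{equation}

Following Barles and Perthame (see \cite[Section~6]{CIL}), let $\overline u(t,\mu)$ and $\underline u(t,\mu)$ be the upper and the lower limit of $V^N(s,\bx)$ as $N\to\infty$ and $(s,\mu_\bx)\to(t,\mu)$.

\begin{lemma}\label{L:relaxed}
The function $\overline u$ is a subsolution and $\underline u$ is a supersolution of \eqref{E:TVP}.
\end{lemma}

\begin{proof}
We treat $\overline u$; the other case is symmetric. This function is upper semicontinuous. By \eqref{E:barrier}, it is bounded and equals $h$ at time $T$.

Let $(t_0,\mu_0)$ maximize $\overline u-\varphi$ over a compact neighborhood $U\subset(0,T)\times\cP$. Let $(e_l)_l$ be the real trigonometric basis, and put
\[
\varphi_k(t,\mu):=\varphi(t,\mu)+(t-t_0)^2+\sum_{l\le k}\bigl(\mu(e_l)-\mu_0(e_l)\bigr)^4.
\]
Along a sequence $N\to\infty$ that realizes $\overline u(t_0,\mu_0)$, maximize $V^N-\varphi_k^N$ subject to $(t,\mu_\bx)\in U$. A limit point $(t_k,\mu_k)$ of the maximizers satisfies $(\overline u-\varphi_k)(t_k,\mu_k)\ge(\overline u-\varphi)(t_0,\mu_0)$. Hence $t_k=t_0$ and $\mu_k(e_l)=\mu_0(e_l)$ for $l\le k$. In particular, $\mu_k\to\mu_0$, and $(t_0,\mu_k)$ is an interior point of $U$ for large $k$. By Lemma~\ref{L:consistent}, $\partial_t\varphi_k+\cF\varphi_k\ge0$ at $(t_0,\mu_k)$. At that point the derivatives of $\varphi_k$ in the equation coincide with those of $\varphi$. Let $k\to\infty$, and use the continuity of $\partial_t\varphi+\cF\varphi$.
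\end{proof}

\begin{theorem}[Existence, uniqueness, and convergence]\label{T:exist}
Let $\lambda>0$. Then \eqref{E:TVP} has a unique solution $u$, and
\begin{equation}\label{E:conv}
\lim_{N\to\infty}\ \sup_{(t,\bx)\in(0,T]\times\T^N}|V^N(t,\bx)-u(t,\mu_\bx)|=0.
\end{equation}
\end{theorem}

\begin{proof}
Theorem~\ref{T:comp} gives uniqueness and, with Lemma~\ref{L:relaxed}, the inequality $\overline u\le\underline u$. So $u:=\overline u=\underline u$ is a solution, and the convergence is uniform on compact time intervals. The same argument on $(-1,T]$ gives \eqref{E:conv}.
\end{proof}

\begin{remark}
Formula \eqref{E:proj}, and with it Lemmas~\ref{L:consistent} and~\ref{L:relaxed}, holds for every $\varphi$ with continuous derivatives $\partial_t\varphi$, $\partial_\mu\varphi$, $\partial_x\partial_\mu\varphi$, $\partial^2_\mu\varphi$. Thus $u$ is also the unique solution for this larger and more common class of test functions.
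\end{remark}

\section{Stability and the degenerate case}\label{S:stab}
The particle approximations converge even without non-degeneracy.

\begin{theorem}[Vanishing viscosity]\label{T:degenerate}
Let $\lambda\ge0$. For $\kappa>0$, let $u^\kappa$ be the solution of \eqref{E:TVP} with $H+\kappa\tr M$ in place of $H$. As $\kappa\downarrow0$, the functions $u^\kappa$ converge uniformly to a solution $u$ of \eqref{E:TVP}, and \eqref{E:conv} holds.
\end{theorem}

\begin{proof}
Since $P\le Q$ on $\cC$, the function $H+\kappa\tr M$ satisfies \textbf{H}$(H)$ with the ellipticity constant $\lambda+\kappa>0$. Let $V^{N,\kappa}$ be the corresponding solution of \eqref{E:TVPN}. By Lemma~\ref{L:finite}, $|V^{N,\kappa}-V^{N,\kappa'}|\le\varpi(|\kappa-\kappa'|)$ for all $\kappa,\kappa'\ge0$. By Theorem~\ref{T:exist}, the same bound holds for $|u^\kappa-u^{\kappa'}|$ if $\kappa,\kappa'>0$. So $u^\kappa$ has a uniform limit $u$, and the upper limit in \eqref{E:conv} is at most $2\varpi(\kappa)$ for each $\kappa>0$. By Lemma~\ref{L:relaxed}, $u$ is a solution.
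\end{proof}

In contrast, Theorem~\ref{T:comp} is false for $\lambda=0$.

\begin{example}
Let $H=-\frac12|p|^2$, $\cI=0$, and $h(\mu):=(1-\min_xW_2(\mu,\delta_x))^+$. Put $u(t,\mu):=1$ if $\mu$ is a Dirac measure and $u(t,\mu):=0$ otherwise. Then $u$ is upper semicontinuous and $u\le h$. It is constant in $t$, and it is constant along $s\mapsto(\id+s\,\partial_\mu\varphi)_\#\mu$ for small $|s|$. Hence $\partial_t\varphi=0$ and $\int|\partial_\mu\varphi|^2d\mu=0$ at each local maximum of $u-\varphi$. So $u$ is a subsolution.

Now let $v(T,\cdot):=h$ and
\[
v(t,\mu):=\min_\nu\bigl[h(\nu)+\cW(\mu,\nu)/(T-t)\bigr],\qquad t<T.
\]
This function is continuous. Take an optimal pair $(X,Y)$ for $\mu$ and a minimizer $\nu$, and put $S:=(Y-X)/(T-t)$. Then $v(t+s,[X+sS])\le v(t,\mu)-\frac s2\E|S|^2$ for small $s>0$. At a local minimum of $v-\varphi$, we obtain
\[
\partial_t\varphi-\tfrac12\E|\partial_\mu\varphi(X)|^2\le\partial_t\varphi+\E\bigl[\partial_\mu\varphi(X)\cdot S+\tfrac12|S|^2\bigr]\le0.
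\]
So $v$ is a supersolution. However, $\nu=\frac12(\delta_y+\delta_{-y})$ with small $|y|>0$ shows that
\[
v(t,\delta_0)\le1-|y|+\frac{|y|^2}{2(T-t)}<1=u(t,\delta_0).
\]
\end{example}

We do not know whether continuous solutions are unique when $\lambda=0$.

\section{Applications to differential games}\label{S:games}
Consider the game \eqref{E:SDE}--\eqref{E:payoff} on $\T^N$. Assume \textbf{H}$(\cI)$, and let $\ell$ and $h$ be Lipschitz in the state variables as well. Let $V^{N,+}$ and $V^{N,-}$ be the upper and the lower value in non-anticipating strategies. For bounded Lipschitz data and compact control sets, Fleming and Souganidis \cite{FS} proved that these values are the viscosity solutions of the upper and the lower Isaacs equation. That is, $V^{N,+}$ solves \eqref{E:TVPN} with $H=0$, and $V^{N,-}$ solves the same problem with $\max_{\mathbf b}\min_{\mathbf a}$.

Put $\cI^+:=\cI$ and $\cI^-u:=\sup_{m_2}\inf_m\cL^mu$. Here $m_2$ is a measure on $\T\times B$ over $\mu$, and $m$ lies over $m_2$.

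\begin{theorem}
(i) There are continuous functions $u^\pm$ such that $V^{N,\pm}(t,\bx)-u^\pm(t,\mu_\bx)\to0$ uniformly. They solve $\partial_tu^\pm+\cI^\pm u^\pm=0$ with $u^\pm(T,\cdot)=h$.

(ii) If $\sigma\sigma^\top$ is uniformly positive definite, then they are the only solutions.

(iii) If $\cI^+\varphi=\cI^-\varphi$ for all test functions $\varphi$, then $u^+=u^-$.
\end{theorem}

\begin{proof}
For the upper value, (i) is Theorem~\ref{T:degenerate}, and (ii) follows from Remark~\ref{R:hyp}(ii) and Theorem~\ref{T:comp}. For the lower value, apply these results to $-V^{N,-}$, with $A$ and $B$ interchanged and with $(\ell,h)$ replaced by $(-\ell,-h)$. In case (iii), the two equations with added viscosity $\kappa>0$ coincide, and hence so do their unique solutions. Let $\kappa\downarrow0$.
\end{proof}

\appendix
\section{Smoothness of the transport cost}
Let $\mathcal A$ be the affine space of functions in $C^3(\T)$ with integral $1$. The next lemma is the usual linearization of the Monge--Amp\`ere equation; compare Loeper \cite{Lo}.

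\begin{lemma}\label{L:smooth}
Each pair of smooth positive densities has a neighborhood in $\mathcal A\times\mathcal A$ on which $\cW$ is of class $C^2$. On it, the derivative of $\cW$ is $(\phi,-\psi)$, and the potentials, taken modulo constants, are $C^1$ functions of the densities with values in $C^2(\T)$.
\end{lemma}

\begin{proof}
Let the index $0$ indicate zero mean. Near the solution of Proposition~\ref{P:CE}, the map
\[
(\phi,\rho_1,\rho_2)\mapsto\rho_2\circ(\id-\nabla\phi)\,\det(I-\nabla^2\phi)-\rho_1
\]
is of class $C^1$ from $C_0^{2,1/2}(\T)\times\mathcal A\times\mathcal A$ to $C_0^{0,1/2}(\T)$. The cofactor matrix of $I-\nabla^2\phi$ is divergence free. Hence the derivative in $\phi$ at that solution is
\[
\dot\phi\mapsto-\dv\bigl(\rho_1(I-\nabla^2\phi)^{-1}\nabla\dot\phi\bigr),
\]
which is an isomorphism by Schauder theory. The implicit function theorem gives, for nearby densities, a solution $\phi$ with $\nabla^2\phi<I$ that is a $C^1$ function of $(\rho_1,\rho_2)$. With $\psi$ defined as before, \eqref{E:contact} holds, so $(\phi,\psi)$ is optimal in the Kantorovich dual problem. For positive densities, optimal potentials are unique up to a constant. Interchanging the densities therefore shows that $\psi$ is a $C^1$ function of them as well. Finally, $\cW$ is convex, and $(\phi,-\psi)$ is a continuous selection of its subdifferential. So it is the derivative of $\cW$.
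\end{proof}

\begin{lemma}\label{L:cyl}
Fix $r>0$. There are cylindrical functions $\cW_r^n$, with first variations $(f^n,-g^n)$ satisfying $\nabla^2f^n\le I$ and $\nabla^2g^n\ge-I$, such that
\[
\cW^n_r\to\cW_r,\qquad(\nabla f^n,\nabla g^n)\to(\nabla f_r,\nabla g_r)\text{ in }C^1(\T),\qquad(\cW_r^n)''(S,S')\to\cW_r''(S,S').
\]
All limits are uniform in $\mu,\nu,X,Y$ and in $|S|,|S'|\le1$.
\end{lemma}

\begin{proof}
Let $\gamma^n$ be the $n$th symmetric Fourier partial sum of $\gamma_r$. Then $\gamma^n\to\gamma_r$ in every $C^k(\T)$. For large $n$, the function $\gamma^n$ is thus an even positive probability density. Put $\cW_r^n(\mu,\nu):=\cW(\gamma^n*\mu,\gamma^n*\nu)$. By Lemma~\ref{L:smooth}, this is a $C^2$ function of finitely many Fourier coefficients on a neighborhood of their compact range. After a cutoff it is cylindrical. Up to constants, $f^n$ and $g^n$ are the convolutions of $\gamma^n$ with the potentials of $(\gamma^n*\mu,\gamma^n*\nu)$. This gives the one-sided bounds.

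The pairs $(\mu_r,\nu_r)$ form a compact subset of $\mathcal A\times\mathcal A$. On a neighborhood of it, $\cW$, its first two derivatives, and the potentials are continuous. The curves $s\mapsto\E\gamma^n(\cdot-X-sS)$ and their first two derivatives at $s=0$ converge in $C^3(\T)$ to those with $\gamma_r$, uniformly in $X$ and in $|S|\le1$. The same holds for $(Y,S')$. The limits now follow from the chain rule.
\end{proof}

\end{document}
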